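# Haar measure on loop groups: uniqueness, welding, and the affine Harish-Chandra formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a compact, simple, simply connected Lie group. For every real $l\ge0$ we prove that the completed loop group carries exactly one two-sided Haar measure of level $l$. We compute its diagonal distribution and deduce Schur orthogonality for positive energy representations, with dimension replaced by quantum dimension. At level zero the measure is invariant under reparametrisation of the circle. These results settle conjectures of Pickrell. We also prove that one Birkhoff factor determines the whole loop up to a unitary constant. The law of one factor is Baverez's unitarising measure, which we identify as the limit law of an explicit Brownian motion.

## 1. Introduction

### Setting

Let $G$ be the complexification of $K$, with Lie algebra $\mathfrak g$ and triangular decomposition $\dot N^-,\ TA,\ \dot N^+$, where $T\subset K$. Normalise the invariant form so that the highest root satisfies $(\theta,\theta)=2$, and identify $\mathfrak a=\operatorname{Lie}A$ with its dual.

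For the affine algebra we use the simple roots $\alpha_0=\delta-\theta,\alpha_1,\dots$, the Chevalley generators $e_i,h_i,f_i$, the fundamental weights $\omega_i$, the Weyl group $\mathcal W$, and $d=z\partial_z$. Weights are real and taken modulo $\delta$. A weight $\Lambda$ is determined by its level and its finite part $\dot\Lambda\in\mathfrak a$. It is *dominant* if all $\Lambda(h_i)\ge0$. The weight $\rho=\sum\omega_i$ has level $\check h$, the dual Coxeter number.

The group $\mathcal K$ of polynomial loops in $K$ acts on both sides of the formal completion
$$\mathbf L=G((z^{-1}))\times_{G[z,z^{-1}]}G((z)).$$
Let $N^\pm\subset G[[z^{\pm1}]]$ consist of the series with constant term in $\dot N^\pm$. A point of the big cell $\mathbf L_0=N^-TAN^+$ is written
$$g=x\,\tau\,a\,u=g_-g_0g_+,\qquad g_-(\infty)=g_+(0)=1,\quad g_0\in G.$$

On the Kac–Moody $\mathbb C^*$-bundle over $\mathbf L$ we have the highest matrix coefficients $\sigma_i(g)=\langle gv_{\omega_i},v_{\omega_i}\rangle$. Put $|\sigma|^{2\Lambda}=\prod_i|\sigma_i|^{2\Lambda(h_i)}$. If $\Lambda$ has level $l$, then
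$$|\sigma|^{2\Lambda}=|\sigma_0|^{2l}a^{2\dot\Lambda}.\tag{1}$$
Unitary loops are always lifted to the unitary form of the central extension, so the ratios below are well defined.

**Definition.** A *Haar measure of level $l$* is a probability measure $\mathbf m$ on $\mathbf L_0$ such that, for all $\gamma,\gamma'\in\mathcal K$, we have $\gamma g\gamma'\in\mathbf L_0$ almost surely and
$$\int F(\gamma g\gamma')\left|\frac{\sigma_0(\gamma g\gamma')}{\sigma_0(g)}\right|^{2l}d\mathbf m(g)=\int F\,d\mathbf m\qquad(F\ge0).\tag{2}$$
A measure $\mu$ on the big cell $N^-$ of the flag variety $\mathbf L/TAN^+$ is *$\Lambda$-covariant* if, for all $\gamma\in\mathcal K$, we have $\gamma x\in N^-$ almost everywhere and
$$\int F(\gamma x)\,j_\Lambda(\gamma,x)\,d\mu(x)=\int F\,d\mu,\qquad j_\Lambda(\gamma,x)=\frac{|\sigma(\gamma x)|^{2\Lambda}}{|\sigma(x)|^{2\Lambda}}.\tag{3}$$

Equation (2) is the transformation law of the formal expression $|\sigma_0(\gamma)|^{2l}D\gamma$. For $l=0$ it is bi-invariance.

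### Previous results

Pickrell constructed a Haar measure of level $0$ as a subsequential limit of Wiener measures [P1, P2], and treated line-bundle-valued deformations in [P1]. In [P1–P4] he conjectured uniqueness, reparametrisation invariance, a formula for the law of $a$, and an analytic Peter–Weyl theorem. These are presented as open in [P4]. To my knowledge they were unknown even for $SU(2)$.

Baverez [B1, Theorem 1.1(1)] states existence and uniqueness, for $l>0$, of a left-covariant law for the single factor $g_-$. After $z\mapsto1/z$, his $\check\kappa$ is our $l$ and his potential $\mathscr S$ is $-\log|\sigma_0|^2$. His uniqueness argument uses finiteness of all moments. However, Lemma 2.1 below shows that the $e_\theta z^{-1}$-coefficient $\eta$ of $g_-$ satisfies
$$\mathbb P(|\eta|^2>s)=(1+s)^{-l-1}.$$
We therefore use no result of [B1]. We also do not use Pickrell's existence theorems.

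### New results

**Theorem 1.** Let $l\ge0$ be real and put $\kappa=l+\check h$.

**(a)** There is exactly one Haar measure $\mathbf m_l$ of level $l$.

**(b)** Almost surely $g_-$ converges on $|z|>1$ and $g_+$ converges on $|z|<1$. Equation (2) holds for all real-analytic loops in $K$. The measure is invariant under $g\mapsto g^*$, where $g^*(z)=g(1/\bar z)^*$. On a set of full measure, $g_-$ determines the coset $gK$.

**(c)** The measure $\mathbf m_0$ is invariant under orientation-preserving analytic diffeomorphisms of the circle.

**(d)** If $\lambda\in\mathfrak a_{\mathbb C}$ and $0<(\operatorname{Re}\lambda,\alpha)<\kappa$ for all positive roots $\alpha$ of $\mathfrak g$, then
$$\int a^{2(\lambda-\dot\rho)}\,d\mathbf m_l=\frac{\Delta(\dot\rho)}{\Delta(\lambda)},\qquad \Delta(\lambda)=\prod_{\alpha>0}\sin\frac{\pi(\lambda,\alpha)}{\kappa}.$$

**(e)** Let $l$ be an integer. For $v,w$ in an integrable highest weight module $L(\Lambda)$ of level $l$, put $\phi^\Lambda_{v,w}(g)=\langle gv,w\rangle/\sigma_0(g)^l$. These functions lie in $L^2(\mathbf m_l)$, and
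$$\int\phi^\Lambda_{v,w}\,\overline{\phi^{\Lambda'}_{v',w'}}\,d\mathbf m_l=\delta_{\Lambda\Lambda'}\,\frac{\langle v,v'\rangle\,\overline{\langle w,w'\rangle}}{\dim_q\Lambda},\qquad \dim_q\Lambda=\frac{\Delta(\dot\Lambda+\dot\rho)}{\Delta(\dot\rho)}.$$

Part (b) supplies the second Birkhoff factor, whose measurability is assumed in [B1, §5.4]. It also shows that the two factors have the same law up to reflection. Gluing along an analytic Jordan curve in a closed Riemann surface $\Sigma$, as in [P4], pushes $\mathbf m_0$ to a probability measure on $\mathrm{Bun}_G(\Sigma)$. By (c), this measure does not depend on the parametrisation of the oriented curve.

The proof rests on an explicit description of the one-sided measures. Let $\xi$ be a weight of level $\kappa>0$, and put
$$\varphi_t=B_t+t(\dot\xi+\kappa d),$$
where $B$ is Brownian motion in $\mathfrak a$ with covariance $t/2$. Let $(F_j)$ be an $L^2(S^1)$-orthonormal basis of root vectors of $\mathfrak n^-=\operatorname{Lie}N^-$. Put $W_t=\sum_jW^j_tF_j$, where the $W^j$ are complex Brownian motions with $\mathbb E|W^j_t|^2=2t$, independent of each other and of $B$. Solve
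$$dn_t=n_t\,\mathrm{Ad}(e^{\varphi_t})\,dW_t,\qquad n_0=1.\tag{4}$$

**Theorem 2.**

**(a)** A $\Lambda$-covariant probability measure exists if and only if $\Lambda(h_i)>-1$ for all $i$. In that case (4), with $\xi=\Lambda+\rho$, has a limit $n_\infty$, and its law $\mu_\Lambda$ is $\Lambda$-covariant.

**(b)** If $\Lambda$ is dominant, $\mu_\Lambda$ is the only such measure. For $l\ge0$, the law of $n_\infty\, n_\infty(\infty)^{-1}$ is the only $l\omega_0$-covariant law for $g_-$.

**(c)** The measures $\mu_\Lambda$ of a given level are mutually absolutely continuous.

We do not prove uniqueness at negative level, or completeness of the functions in Theorem 1(e) among holomorphic functions. Of Pickrell's root subgroup product conjecture we prove only the one-sided part (Proposition 3.3). His conjecture on the Goldman volume is not addressed.

**Sources of ideas.** In rank one, Section 3 is a form of the identities of Dufresne [Du] and Matsumoto–Yor [MY]. Chhaibi [C] studied a totally positive, finite-dimensional analogue of $n_\infty$. Baverez asked whether the Sugawara operators generate Markov processes [B1, §1.4.4], and used Knizhnik–Zamolodchikov equations in [B2]. Section 5 combines Bismut's integration by parts with the dyadic control scheme of Lebeau–Robbiano [LR]. Section 6 is a cocycle reduction in the spirit of Zimmer [Z].

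## 2. Structural facts

For the standard structure theory used here, see [K, KP, Ka, PS, P1, P4].

Let $G_i\cong SL_2(\mathbb C)$ be the subgroup attached to $\alpha_i$, and let $K_i=G_i\cap\mathcal K\cong SU(2)$. The groups $K_i$ generate $\mathcal K$. Let $A_i=\ker\alpha_i\subset A$, and let $N_i^\pm\subset N^\pm$ be the subgroups omitting the roots $\pm\alpha_i$. Put
$$S=AN^+,\qquad S_i=A_iN_i^+,\qquad P_i=G_iTS_i,\qquad\mathcal F=\mathbf L/TS.$$
The group $S_i$ is normal in $P_i$. The flag variety $\mathcal F$ is the disjoint union of the $N^-$-orbits $\mathcal F_w$ of the points $w\in\mathcal W$. We have $\mathcal F_e=N^-$ and $w^{-1}\mathcal F_w\subset\mathcal F_e$.

**(F1) Levi coordinates.** The set $N_i^-P_i\supset\mathbf L_0$ is stable under $G_i\times G_i$. Write its points as
$$g=n\,\ell\,\tau'a'u',\qquad n\in N_i^-,\ \ell\in G_i,\ \tau'\in T,\ a'\in A_i,\ u'\in N_i^+.$$
The functions $|\sigma_j|$ for $j\ne i$, and $|\sigma_i/\ell_{11}|$, are $G_i$-bi-invariant. On $\mathbf L_0$ we have $a=|\ell_{11}|^{h_i}a'$, and $\eta=\ell_{21}/\ell_{11}$ is the $f_i$-coefficient of $\log x$.

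**(F2) Cells.** If $s_iw>w$, then $\mathcal F_w\sqcup\mathcal F_{s_iw}$ is one orbit of the parabolic subgroup opposite to $P_i$. It fibres $G_i$-equivariantly over $\mathbb P^1$, and the fibre over $\infty$ is $\mathcal F_{s_iw}$. Put
$$k_i(\eta)=(1+|\eta|^2)^{-1/2}\begin{pmatrix}\bar\eta&1\\-1&\eta\end{pmatrix}\in K_i,$$
which sends $\infty$ to $\eta$. Then $(\eta,y)\mapsto k_i(\eta)y$ is a homeomorphism $\mathbb C\times\mathcal F_{s_iw}\to\mathcal F_w$. The fibration also shows that every $\mathcal K$-invariant probability measure on $\mathcal F$ is carried by $\mathcal F_e$.

**(F3) Heights.** Let $N_{(n)}\subset N^+$ be the subgroup given by the roots of height at least $n$. For $n\ge2$ put
$$U_{i,n}=\bigcap_{\gamma\in K_i}\gamma N_{(n)}\gamma^{-1}.$$
Each term contains $N_{(n+3)}$, because $(\operatorname{ad}f_i)^4=0$, so finitely many terms suffice. The group $U_{i,n}$ is normal in $P_i$. An element of $\mathfrak n^+$ commuting with every $f_i$ is zero [K, Lemma 1.5]. Applying this to components of height $n$ gives
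$$\bigcap_iU_{i,n}\subset N_{(n+1)}.$$

**(F4) Analytic loops.** Let $N^-_{\rm an}\subset N^-$ consist of the series converging on $|z|>1$. Analytic loops act on the left of $\bigcup_wN^-_{\rm an}wTS$, by Birkhoff factorisation on a circle $|z|=1+\epsilon$. Where $g,\gamma g\in\mathbf L_0$, both $\gamma g$ and $j_\Lambda(\gamma,g)$ are continuous in $\gamma$ for uniform convergence on an annulus. For an analytic loop $Z$ in $\operatorname{Lie}K$, the function $t\mapsto j_{\omega_0}(e^{tZ},g)$ is real-analytic, and
$$\partial_t\big|_{t=0}\,j_{\omega_0}(e^{tZ},g)=-2\operatorname{Re}\frac1{2\pi i}\oint(Z,dg_-\,g_-^{-1}).\tag{5}$$

For $p>0$ let $\pi_p$ be the probability measure $\frac p\pi(1+|\eta|^2)^{-1-p}d^2\eta$ on $\mathbb C$.

**Lemma 2.1.** A probability measure $\mu$ satisfies (3) for all $\gamma\in K_i$ if and only if $(1+|\eta|^2)^{\Lambda(h_i)}\mu$ is $K_i$-invariant. In that case $\Lambda(h_i)>-1$, and $\eta$ has law $\pi_{\Lambda(h_i)+1}$.

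*Proof.* By (F1), $|\sigma|^{2\Lambda}(1+|\eta|^2)^{\Lambda(h_i)}$ is left $K_i$-invariant. This gives the equivalence. A rotation-invariant measure on $\mathbb P^1$ that is finite on compact subsets of $\mathbb C$ is a multiple of $\pi_1$, which gives the rest. ∎

## 3. The Brownian construction

Equation (4) is solved in each *jet group*, the quotient of $N^-$ obtained by reducing modulo a power of $z^{-1}$. Its Itô and Stratonovich forms agree, since it is holomorphic and the noise is complex isotropic.

The process $b_t=n_te^{\varphi_t}$ satisfies $b^{-1}\circ db=d\varphi+dW$. Its laws $P^t_\xi$ form a convolution semigroup and are invariant under conjugation by $T$. It acts on every $\mathcal F_w$, and on $\mathcal F_e$ by $b_t\cdot x=n_t\,\mathrm{Ad}(e^{\varphi_t})x$. For estimates we fix a faithful matrix representation of $G$.

**Lemma 3.1.** Suppose all $\xi(h_i)>0$. Almost surely $n_t$ converges locally uniformly on $|z|>1$, and its limit $n_\infty$ converges on no larger disc about $\infty$. For every $x\in N^-$ we have $b_t\cdot x\to n_\infty$ coefficientwise, and locally uniformly if $x\in N^-_{\rm an}$.

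*Proof.* Almost surely there is $\epsilon>0$ such that, for all large $t$ and all positive roots $\beta$,
$$\beta(\varphi_t)\ge\epsilon t\,\mathrm{ht}(\beta).$$
On bounded time intervals, $\beta(\varphi_t)$ is bounded below uniformly in $\beta$. So, given $\varphi$, the noise in (4) at a point $z$ has finite total variance, locally uniformly in $|z|>1$. By Gronwall's inequality, $n_t(z)$ is conditionally a martingale bounded in $L^2$, locally uniformly in $z$. Martingale convergence on circles and Cauchy's formula give the convergence of $n_t$. The same lower bound gives $\mathrm{Ad}(e^{\varphi_t})x\to1$.

Let $g_m$ be the coefficient of $z^{-m}$ in $n_\infty n_\infty(\infty)^{-1}$, and let $W^{(m)}$ be that of $W$. By (4),
$$g_m=\int_0^\infty e^{-m\kappa t}\,\mathrm{Ad}\big(n_t(\infty)e^{B_t+t\dot\xi}\big)\,dW^{(m)}_t+\text{(a function of $B$ and the lower modes)}.$$
Conditionally on $B$ and the lower modes, this is Gaussian. Its variance in each direction of $\mathfrak g$ is at least $\epsilon'/m$, where $\epsilon'>0$ is random but does not depend on $m$. Thus $\mathbb P(|g_m|\le1/m)\to0$, and almost surely $|g_m|>1/m$ infinitely often. ∎

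Write $\mu_\Lambda$ for the law of $n_\infty$ when $\xi=\Lambda+\rho$. It satisfies $P^t_\xi*\mu_\Lambda=\mu_\Lambda$.

Let $\Pi_{i,p}$ be the law of $k_i(\eta)\tau$, where $\eta\sim\pi_p$ and $\tau$ is independent and uniform in $T$.

**Lemma 3.2.** If $p=\xi(h_i)>0$, then $P^t_\xi*\Pi_{i,p}=\Pi_{i,p}*P^t_{s_i\xi}$.

*Proof.* Write $b_t=n'_t\,\ell_t\,e^{\varphi_t^\perp}$, where $n_t'\in N_i^-$, the matrix $\ell_t\in G_i$ is lower triangular, and $\alpha_i(\varphi_t^\perp)=0$. The process $\varphi^\perp$ commutes with $G_i$, is independent of $\ell$, and has the same law for $\xi$ and $s_i\xi$. Moreover
$$dn'=n'\,\mathrm{Ad}(\ell e^{\varphi^\perp})\,dW',$$
where $W'$, the component of $W$ in $\mathfrak n_i^-$, is independent of $(\ell,\varphi^\perp)$.

The group $K_i$ acts unitarily on $\mathfrak n_i^-$. Hence the conditional law of $n'$ depends on $\ell$ only through the path $\ell_tK_i$ in $\mathbb H^3=G_i/K_i$. Rotating this path by $k\in K_i$ conjugates that conditional law by $k$.

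Write the path as $(\zeta_t,r_t)\in\mathbb C\times\mathbb R_+$, starting at $o=(0,1)$. After a linear change of time, $d\zeta=r\,dW^{\alpha_i}$ and $-\log r$ is a standard Brownian motion with drift $p$. Call this law $Q_p$. Replacing $\xi$ by $s_i\xi$ replaces $Q_p$ by $Q_{-p}$. The law $Q_1$ is hyperbolic Brownian motion, so it is $K_i$-invariant. By Girsanov's theorem, on $[0,t]$,
$$dQ_{\pm p}=r_t^{1\mp p}\,e^{-(p^2-1)t/2}\,dQ_1 .$$

Let $\eta\sim\pi_p$ be independent of the path. Consider two pairs, each consisting of a path and a boundary point $\eta'$:

* a $Q_p$-path, with $\eta'=\ell_tk_i(\eta)\infty=\zeta_t+r_t\eta$;
* a $Q_{-p}$-path rotated by $k_i(\eta)$, with $\eta'=\eta$.

The height of $k_i(\eta)^{-1}(\zeta,r)$ is $(1+|\eta|^2)r/(r^2+|\zeta-\eta|^2)$. It follows that both pairs have density
$$\frac p\pi\,e^{-(p^2-1)t/2}\left(\frac{r_t}{r_t^2+|\zeta_t-\eta'|^2}\right)^{1+p}$$
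with respect to $Q_1\otimes d^2\eta'$.

An element of $G_i$ is determined modulo $T$ by the images of $o$ and $\infty$. So $b_tk_i(\eta)T$ under $\xi$ has the same law as $k_i(\eta)b_tT$ under $s_i\xi$. The lemma follows from the conjugation invariance of $P^t_{s_i\xi}$ under $T$. ∎

Let $w=s_{i_1}\cdots s_{i_n}$ be reduced, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. By (F2), each $x\in\mathcal F_e$ is uniquely of the form
$$x=k_{i_1}(\eta_1)\cdots k_{i_n}(\eta_n)\,y,\qquad y\in\mathcal F_{w^{-1}}.$$

**Proposition 3.3.** Under $\mu_\Lambda$, the variables $\eta_1,\dots,\eta_n,y$ are independent. The law of $\eta_j$ is $\pi_{p_j}$, where $p_j=(\Lambda+\rho)(\beta_j^\vee)$, and the law of $y$ is $T$-invariant.

*Proof.* Let $\Pi=\Pi_{i_1,p_1}*\cdots*\Pi_{i_n,p_n}$. Lemma 3.2 gives
$$P^t_\xi*(\Pi*\delta_{w^{-1}})=\Pi*(P^t_{w^{-1}\xi}*\delta_{w^{-1}}).$$
We have $\tau k_i(\eta)=k_i(\tau^{-\alpha_i}\eta)\,s_i(\tau)$. So, for $T$-invariant $\nu$, the measure $\Pi_{i,p}*\nu$ is $T$-invariant and is the image of $\pi_p\otimes\nu$. The right side therefore has the asserted product form. The left side converges weakly to $\mu_\Lambda$ by Lemma 3.1. The product form passes to the limit because the coordinates are a homeomorphism. ∎

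*Proof of Theorem 2(a).* Necessity is Lemma 2.1. For sufficiency take $w=s_i$, and let $\nu$ be the law of $y$. Then $(1+|\eta|^2)^{\Lambda(h_i)}\mu_\Lambda$ is a multiple of the image of $\pi_1\otimes\nu$. That image is $\int_{K_i}k\nu\,dk$, which is $K_i$-invariant. Apply Lemma 2.1 for each $i$. ∎

## 4. One-sided uniqueness

For $X$ in the affine algebra, let $V_X$ be the holomorphic vector field of its left action on $\mathcal F_e$. Put
$$D_X=V_X+\sum_i\Lambda(h_i)\,X\log\sigma_i .$$
A *test function* is a smooth compactly supported function on a jet group. The operators $D_X$ involve unbounded higher coordinates, so the integrability in the next lemma needs proof.

**Lemma 4.1.** Let $\Lambda$ be dominant and let $\mu$ be a $\Lambda$-covariant probability measure. For $X\in\mathfrak g[z,z^{-1}]$ and a test function $F$, the function $(D_X-\overline{D_{X^*}})F$ is $\mu$-integrable and has integral zero.

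*Proof.* By considering $X-X^*$ and $i(X+X^*)$, it suffices to treat $\mathcal D=D_Z+\overline{D_Z}$ with $Z^*=-Z$. Such $Z$ are real linear combinations of the elements
$$Z=Ez^m-E^*z^{-m},\qquad E\in\mathrm{Ad}(K)e_\theta,\quad m\ge0.\tag{6}$$
Fix one of these. It acts locally finitely on integrable modules, with eigenvalues in $i\mathbb Z$.

Every polynomial on $N^-$ is a ratio $\langle xv_M,w\rangle/\langle xv_M,v_M\rangle$ in some integrable module $L(M)$. Hence, along $t\mapsto e^{tZ}x$, each jet coordinate is a ratio of trigonometric polynomials, and each $\sigma_i$ is a trigonometric polynomial. The degrees are bounded independently of $x$.

The real coordinates of the jet therefore have a bounded number of intervals of monotonicity in $[0,2\pi]$. Since $F$ has compact support, $f(t)=F(e^{tZ}x)$ extends to a smooth periodic function whose total variation is bounded independently of $x$.

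As $\Lambda$ is dominant, $J(t)=j_\Lambda(e^{tZ},x)$ is absolutely continuous and periodic. It too has a bounded number of intervals of monotonicity. Compactness of unit spheres in spaces of trigonometric polynomials gives $\sup J\le C\int_0^{2\pi}J$. Consequently
$$\int_0^{2\pi}|(fJ)'|\,dt\le C\int_0^{2\pi}J\,dt,\qquad\int_0^{2\pi}(fJ)'\,dt=0,$$
with $C$ independent of $x$. Now $(fJ)'(t)=(\mathcal DF)(e^{tZ}x)J(t)$. Integrating in $x$ and using (3) gives first $\int|\mathcal DF|\,d\mu\le C$, and then $\int\mathcal DF\,d\mu=0$. ∎

*Proof of Theorem 2(b).* Polynomials on $N^-$ form the restricted dual of the Verma module of highest weight $\Lambda$, and $D_X$ is the transpose of $X$. The Casimir operator acts on that module by $(\Lambda,\Lambda+2\rho)$ [K, §2.6]. Let $(u_a)$ be an orthonormal basis of $\mathfrak a$, and put $\xi=\Lambda+\rho$. After cancelling constants, the Casimir identity reads
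$$\sum_aV_{u_a}^2+2V_{\dot\xi+\kappa d}+2\sum_jD_{F_j^*}V_{F_j}=0.\tag{7}$$
On each jet group the sum is finite. Since (7) is an identity of holomorphic differential operators, it holds on test functions.

Apply (7) to a real test function $F$ and integrate against a $\Lambda$-covariant probability measure $\mu$. By Lemma 4.1 we may replace $D_{F_j^*}$ by $\overline{V_{F_j}}$. Put $R_X=V_X+\overline{V_X}$. For $u\in\mathfrak a$,
$$R_u^2-4V_u^2=(\overline{V_u}-V_u)(\overline{V_u}+3V_u),$$
so the lemma also lets us replace $V_u^2$ by $R_u^2/4$. Taking real parts gives
$$\int\mathcal GF\,d\mu=0,\qquad\mathcal G=\frac14\sum_aR_{u_a}^2+R_{\dot\xi+\kappa d}+\frac12\sum_j\big(R_{F_j}^2+R_{iF_j}^2\big).$$

On each jet group, $\mathcal G$ generates the diffusion with transition laws $P^t_\xi*\delta_x$. This diffusion has smooth coefficients and does not explode, so its martingale problem is well posed. Echeverría's theorem [EK, Theorem 4.9.17] then says that a probability measure annihilating $\mathcal G(C_c^\infty)$ is stationary. Thus $\mu=P^t_\xi*\mu$ for all $t$, and Lemma 3.1 gives $\mu=\mu_\Lambda$.

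When $\Lambda=l\omega_0$, all the operators above preserve functions of $g_-$. The same proof, with test functions of the jets of $g_-$, gives the second assertion. ∎

**Lemma 4.2.** Let $\mu$ be a finite measure on $\mathbf L_0$ that satisfies (3) for the left action, with $x\in N^-_{\rm an}$ almost everywhere. Then (3) holds for all analytic loops in $K$.

*Proof.* The analytic loops for which covariance holds form a group. Suppose that its elements $\gamma_n$ converge to $\gamma$ uniformly on an annulus. By (F4) and Fatou's lemma,
$$\int_{\{\gamma g\in\mathbf L_0\}}F(\gamma g)\,j_\Lambda(\gamma,g)\,d\mu\le\int F\,d\mu$$
for bounded continuous $F\ge0$, and hence for Borel $F\ge0$.

The same inequality holds for $w^{-1}\gamma$, where $w\in\mathcal W$. Apply it to the indicator of the null set $\{g:wg\notin\mathbf L_0\}$. This shows that $\gamma g$ almost never lies over $\mathcal F_w$ when $w\ne e$. So $\gamma g\in\mathbf L_0$ almost everywhere, and likewise for $\gamma^{-1}$. The inequalities for $\gamma$ and $\gamma^{-1}$, with the cocycle identity, now give equality.

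The group is therefore closed under such limits. By Trotter's formula for the elements (6), followed by Fourier approximation, it contains all exponentials of analytic loops in $\operatorname{Lie}K$. These generate the analytic loop group, because $K$ is simply connected. ∎

## 5. Absolute continuity

For $f=\sum_{m\ge0}f_mz^{-m}$, put $\|f\|_s=\sum_m|f_m|e^{\kappa ms}$. This norm is submultiplicative.

**Lemma 5.1.** Condition on $\varphi|_{[0,1]}$. There is a constant $C$, depending on this path, such that for all $v\in\mathfrak n^-$ the laws of $n_1e^v$ and $n_1$ differ by at most $C\|v\|_{1/2}$ in total variation.

*Proof.* Put $n_{t,1}=n_t^{-1}n_1$ and let $0<\epsilon\le1$. On the circle $|z|=e^{-\kappa(t-\epsilon/2)}$, the noise driving $n_{t,1}$ has variance rate at most $C/\epsilon$. Itô's formula and Cauchy's estimates give
$$\big\|\,\|n_{t,1}^{\pm1}\|_{t-\epsilon}\,\big\|_{L^p}\le e^{Cp/\epsilon}\qquad(p\ge2).\tag{8}$$

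We construct a shift of the noise that moves $n_1$ in the direction $n_1v$. For $j\ge1$ put
$$s_j=\frac1{j+1},\qquad\epsilon_j=\frac{s_j-s_{j+1}}3,\qquad I_j=[s_j-\epsilon_j,s_j].$$
Let $\mathrm{pr}_j$ truncate a series to the modes $m\le2^j$. Starting from $v_1=v$, define
$$u_t=\epsilon_j^{-1}\,\mathrm{pr}_j\,\mathrm{Ad}(n_{t,1})v_j\quad(t\in I_j),\qquad v_{j+1}=v_j-\int_{I_j}\mathrm{Ad}(n_{t,1}^{-1})u_t\,dt.$$
Put $u_t=0$ at all other times. The variable $u_t$ depends only on increments of $W$ in $[t,1]$. Moreover
$$v_{j+1}=\epsilon_j^{-1}\int_{I_j}\mathrm{Ad}(n_{t,1}^{-1})(1-\mathrm{pr}_j)\mathrm{Ad}(n_{t,1})v_j\,dt.$$
In particular $v_{j+1}=O(z^{-2^j})$, so on every jet group
$$\int_0^1\mathrm{Ad}(n_{t,1}^{-1})u_t\,dt=v.\tag{9}$$

Next we bound $u$. The last formula for $v_{j+1}$ gives
$$\|v_{j+1}\|_{s_{j+1}}\le e^{-\kappa2^j\epsilon_j}\,Y_j\,\|v_j\|_{s_j},$$
where $Y_j$ is the average over $I_j$ of $\|n_{t,1}\|^2_{s_j-2\epsilon_j}\|n_{t,1}^{-1}\|^2_{s_j-2\epsilon_j}$. By (8), $\|Y_j\|_{L^p}\le e^{Cpj^2}$. Hölder's inequality yields
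$$\big\|\,\|v_j\|_{s_j}\big\|_{L^4}\le\exp\big(Cj^4-C^{-1}2^jj^{-2}\big)\,\|v\|_{1/2}.$$
We also have $\|\mathrm{pr}_jf\|_t\le e^{\kappa2^j\epsilon}\|f\|_{t-\epsilon}$. Taking $\epsilon=2^{-j/2}$ in (8) gives, for $t\in I_j$,
$$\big\|\,\|u_t\|_t\big\|_{L^2}\le e^{C2^{j/2}}\,\big\|\,\|v_j\|_{s_j}\big\|_{L^4}.$$
These bounds are summable in $j$. So $\dot h_t=\mathrm{Ad}(e^{-\varphi_t})u_t$ satisfies
$$\mathbb E\int_0^1|\dot h_t|^2_{L^2(S^1)}\,dt\le C\|v\|_{1/2}^2.$$

By variation of constants and (9), the Malliavin derivative of $n_1$ in the direction $h$ is $n_1v$. Since $\dot h$ is adapted in reversed time, its divergence is a backward Itô integral. Gaussian integration by parts and the Itô isometry [N, §1.3] give
$$\big|\partial_s|_{s=0}\,\mathbb EF(n_1e^{sv})\big|\le C\|F\|_\infty\|v\|_{1/2}$$
for every test function $F$, with $C$ independent of the order of the jet. Apply this to $F(\,\cdot\,e^{sv})$ and integrate over $s\in[0,1]$. The jets generate the Borel $\sigma$-algebra, so the lemma follows. ∎

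*Proof of Theorem 2(c).* Let $\Lambda,\Lambda'$ have the same level. On bounded time intervals the two laws of $\varphi$ are equivalent, and hence so are the two laws of $b_t$.

Let $\mathcal S$ be the support of $\mu_\Lambda$ in $N^-_{\rm an}$, for the locally uniform topology. Stationarity gives $b_t\cdot\mathcal S\subset\mathcal S$ almost surely under $\Lambda$, and therefore under $\Lambda'$. Letting $t\to\infty$ shows that $\mu_{\Lambda'}$ is carried by $\mathcal S$.

Suppose $\mu_\Lambda(E)=0$. The map $x\mapsto\mathrm{Ad}(e^{\varphi_1})x$ is continuous from $N^-_{\rm an}$ to the norm $\|\cdot\|_{1/2}$. By Lemma 5.1, the function
$$x\mapsto\mathbb P\big(b_1\cdot x\in E\ \big|\ \varphi|_{[0,1]}\big)$$
is continuous on $N^-_{\rm an}$. By stationarity it vanishes on $\mathcal S$ for almost every $\varphi$. Stationarity of $\mu_{\Lambda'}$ now gives $\mu_{\Lambda'}(E)=0$. ∎

**Corollary 5.2.** The conditional measures of $\mu_\Lambda$ on the fibres $\mathbb P^1$ of $\mathcal F\to\mathbf L/P_i$ are absolutely continuous.

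*Proof.* In the big cell the fibres are the cosets $x\exp(\mathbb Cf_i)$. With $n'=n_1^{-1}n_\infty$,
$$n_\infty e^{\zeta f_i}=n_1\exp\big(\zeta\,\mathrm{Ad}(n')f_i\big)\,n'.$$
Given $\varphi$, the factors $n_1$ and $n'$ are independent. By Lemma 5.1 and dominated convergence, $\mu_\Lambda e^{\zeta f_i}\to\mu_\Lambda$ in total variation as $\zeta\to0$. So $\mu_\Lambda$ is a total variation limit of its averages over small discs in $\zeta$. These averages have the same image in $\mathbf L/P_i$ and have absolutely continuous conditional measures. ∎

## 6. Construction of the two-sided measure

Fix $l\ge0$. For each $i$, choose a dominant weight $\Lambda^i$ of level $l$ with $\Lambda^i(h_i)=0$.

Let $Y=\mathbf L/S$, whose big cell is $N^-\times T$. The covariant measures $\mu_\Lambda\otimes d\tau$ of level $l$ all define the same measure class on $Y$. Below, "invariant" and "equivariant" refer to the left action of $\mathcal K$, with the identity holding almost everywhere for each group element. Invariant functions on $\mathcal F$ are constant: the restriction of $\mu_{l\omega_0}$ to an invariant set is covariant, so Theorem 2(b) applies.

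We construct an equivariant section $s:Y\to\mathbf L$ and push the measure forward.

**Step 1: a right action of $K_iT$ on $Y$.** The cocycle $j_{\Lambda^i}(\gamma,\cdot)$ is constant on the fibres of $\mathcal F\to\mathbf L/P_i$. Hence the conditional measures of $\mu_{\Lambda^i}$ on these fibres form an equivariant family. By Corollary 5.2 they have no atoms.

An atomless probability measure on $\mathbb P^1$ has a conformal barycentre in $\mathbb H^3$, which is measurable in the measure and $SL_2(\mathbb C)$-equivariant [DE]. Replace each conditional measure by the round measure seen from its barycentre. The result is again $\Lambda^i$-covariant, so it equals $\mu_{\Lambda^i}$ by Theorem 2(b). Thus the conditional measures are round.

Let $E_i$ be the set of $g\in\mathbf L$ that carry the $K_i$-invariant probability measure on $P_i/TS$ to the conditional measure on $gP_i/TS$. It is an equivariant principal $K_iTS_i$-bundle over $\mathbf L/P_i$. By the Iwasawa decomposition of $G_i$, we have $E_i/S_i=Y$ up to null sets.

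We obtain a right action $y\mapsto y\cdot k$ of $K_iT$ on $Y$. It extends the action of $T$, commutes with $\mathcal K$, and preserves $\mu_{\Lambda^i}\otimes d\tau$. Rotations of the circle preserve $\mu_{\Lambda^i}$ and therefore $E_i$.

**Step 2: invariant functions on $Y$ are constant.** The invariant functions in $L^2(\mu_{\Lambda^i}\otimes d\tau)$ form a unitary representation of $K_iT$. Suppose that $K_i$ acts nontrivially. Take a highest weight vector $f$ in an irreducible subrepresentation that is nontrivial on $K_i$.

The function $|f|$ descends to $\mathcal F$, so it is a nonzero constant. On almost every orbit, however, $k\mapsto f(y\cdot k)$ is a binary form of positive degree evaluated on the unit sphere of $\mathbb C^2$. Such a form has a zero, which is a contradiction.

So every $K_i$ acts trivially on invariant functions. Then $T$ does too, and they are constant.

**Step 3: an equivariant section exists.** Let $E\to Y$ be either the $S$-bundle $\mathbf L$ or the $S_i$-bundle $E_i$. Consider closed connected normal subgroups $U$ of the structure group that contain some $N_{(n)}$. Call $U$ *good* if $E/U\to Y$ has a measurable equivariant section.

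By Step 2, two such sections differ by a constant. If $U_1,U_2$ are good, translate one section so that the two agree modulo $U_1U_2$, and intersect the resulting cosets. This shows that $U_1\cap U_2$ is good.

Each $S_i$ is good for $\mathbf L$ by Step 1. Hence so is $\bigcap_iS_i=N_{(2)}$.

Suppose that $N_{(n)}$ is good for $\mathbf L$, with section $s_n$, where $n\ge2$. Fix $i$. After a constant translation, $s_n$ takes values in $E_i/N_{(n)}$. For $k\in K_i$, the map $y\mapsto s_n(y\cdot k)k^{-1}$ shows that $kN_{(n)}k^{-1}$ is good for $E_i$. By (F3), $U_{i,n}$ is good for $E_i$, and hence for $\mathbf L$. Intersecting over $i$ and using (F3) again shows that $N_{(n+1)}$ is good.

Constant translations make the sections $s_n$ compatible. Their inverse limit is an equivariant section $s:Y\to\mathbf L$. By Step 2 it is unique up to right multiplication by a constant in $S$.

**Step 4: normalisation.** The compact torus $\widetilde T=T\times S^1$ acts on the set of equivariant sections by
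$$s\mapsto\Big(y\mapsto R\big(s(R^{-1}y\cdot\tau)\big)\tau^{-1}\Big),$$
where $R$ is a rotation of the circle. This set is an $S$-torsor, and the action is given by a measurable, hence continuous, cocycle. Averaging successively in the vector groups $A$ and $N_{(n)}/N_{(n+1)}$ produces a fixed point. Choose $s$ to be fixed.

By Step 2, for $k\in K_iT$ we have
$$s(y\cdot k)=s(y)\,\iota_i(k)$$
with a constant $\iota_i(k)\in P_i$. The map $\iota_i$ is a measurable, hence continuous, homomorphism. It is the identity on $T$ and commutes with rotations. Its differential therefore sends the plane $\{\zeta e_i-\bar\zeta f_i\}$ into $\mathbb Ce_i\oplus\mathbb Cf_i$. Thus $\iota_i(K_i)\subset G_i$.

Also $s(y)\in E_ic_i$ for a constant $c_i\in G_i\cap S$, so $\iota_i(k)\equiv c_i^{-1}kc_i$ modulo $S_i$. It follows that $\iota_i(k)=c_i^{-1}kc_i$ on $K_i$. As $\iota_i$ fixes $T$, we get $c_i\in A$.

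Multiplying $s$ by an element of $A$, we arrange that $\iota_i$ is the inclusion for all $i\ge1$. There is then a number $q>0$ such that
$$\iota_i(k)(z)=k(z/q)\qquad\text{for all }i\ge0.$$

**Step 5: the measure.** Put $\mathbf m=s_*(\mu_{l\omega_0}\otimes d\tau)$. It is left-covariant and left-ergodic. Let $\Lambda$ have level $l$, with all $\Lambda(h_i)>-1$. By (1), the measure $a^{2\dot\Lambda}\mathbf m$ is left $\Lambda$-covariant. It is equivalent to $s_*(\mu_\Lambda\otimes d\tau)$, and the density is invariant. Hence
$$a^{2\dot\Lambda}\,\mathbf m=C_\Lambda\,s_*(\mu_\Lambda\otimes d\tau),\qquad0<C_\Lambda<\infty.\tag{10}$$
For $\Lambda=\Lambda^i$ this measure is right-invariant under $\iota_i(K_i)$. By (1) and (F1), the law of $g(qz)$ is therefore right-covariant of level $l$ under every $K_i$, and so under $\mathcal K$. In particular $\mathbf m$ is right $K$-invariant.

We record a decomposition for later use. Let $\mathbf m'$ be any probability measure on $\mathbf L_0$ that is left-covariant of level $l$ and right $T$-invariant. Its image on $Y$ is $\mu_{l\omega_0}\otimes d\tau$, by Theorem 2(b). Write $g=s(y)c$ with $c\in S$. The variable $c$ is invariant, so the conditional expectation of any bounded function of $c$ given $y$ is invariant. By Step 2, $c$ is independent of $y$. If $\varrho$ is its law, then
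$$\mathbf m'=\int_S(\mathbf m\,c)\,\varrho(dc).\tag{11}$$

**Step 6: $q=1$.** By Step 5 and Theorem 2(b), the adjoint of $u(qz)$ has law $\mu_{l\omega_0}$. By Lemma 3.1, $g_+$ almost surely has radius of convergence exactly $q$.

Let $\psi$ be a Möbius automorphism of the unit disc close to the identity. Put
$$g^\psi=(g_-\circ\psi)\,g_0\,(g_+\circ\psi),$$
and let $\mathbf m^\psi$ be its law. This law is right $K$-invariant, and hence carried by $\mathbf L_0$.

We have $(\gamma g)^\psi=(\gamma\circ\psi)g^\psi$. Formula (5) is unchanged by this substitution. So
$$j_{\omega_0}(e^{tZ\circ\psi},g^\psi)=j_{\omega_0}(e^{tZ},g)$$
for small $t$, and then for all $t$ by analyticity. By Lemma 4.2, $\mathbf m^\psi$ is left-covariant. It is also ergodic. Indeed, Lemma 4.2, applied to the restriction to an invariant set, shows that the set is invariant under analytic loops, and so its pullback is invariant for $\mathbf m$.

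By (11), $\mathbf m^\psi=\mathbf m\,c$ for a single $c\in S$. Since $G[[z]]=KS$ and $\mathbf m$ is carried by the image of a section, the right stabiliser of $\mathbf m$ in $G[[z]]$ is $K$. Thus $cKc^{-1}\subset K$. Then $c(0)\in A\dot N^+$ normalises $K$, so $c(0)=1$. It follows that $c$ centralises $K$, so $c=1$.

Therefore $g_+$ has the same law as $g_+(\psi(0))^{-1}\,g_+\circ\psi$. Almost surely it extends holomorphically to the disc $\psi^{-1}\{|z|<q\}$, simultaneously for a countable dense set of $\psi$ near the identity.

Suppose $q\ne1$. The Möbius vector field $e^{i\vartheta}-e^{-i\vartheta}z^2$ equals $(1-q^2)e^{i\vartheta}$ at $z=qe^{i\vartheta}$, so it is transverse there to the circle $|z|=q$. The discs above then cover that circle. This contradicts the radius of convergence being $q$.

Hence $q=1$, and **$\mathbf m$ is a Haar measure of level $l$.**

## 7. Uniqueness, welding and reparametrisation

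Parametrise weights of level $l$ by $\lambda=\dot\Lambda+\dot\rho$, and put $p_\beta(\lambda)=(\Lambda+\rho)(\beta^\vee)$. Through its action on $\Lambda+\rho$, the group $\mathcal W$ acts on $\mathfrak a$ by reflections in the walls $(\lambda,\alpha)\in\kappa\mathbb Z$. It contains the translations by $\kappa$ times the coroot lattice.

In the coordinates (F1), with $p=p_{\alpha_i}(\lambda)$,
$$a^{2(\lambda-\dot\rho)}=a^{2\dot\Lambda^i}\,|\ell_{11}|^{2p-2}\,(a')^{2(\lambda-\dot\rho-\dot\Lambda^i)}.\tag{12}$$
The reflection $s_i$ changes $p$ to $-p$ and leaves the last factor unchanged.

Let $e^{\pm r}$ be the eigenvalues of $\ell^*\ell$. Let $k,k'$ be independent and uniform in $K_i$, and let $\mathbf e$ be the first basis vector of $\mathbb C^2$. Then $|\ell k\mathbf e|^2$ is uniform on $[e^{-r},e^r]$, and $|k'_{11}|^2$ is uniform on $[0,1]$. Hence
$$\mathbb E|\ell k\mathbf e|^{2p-2}=\frac{\sinh pr}{p\sinh r}\quad(p\in\mathbb R),\qquad
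\mathbb E|(k'\ell k)_{11}|^{2p-2}=\frac1p\cdot\frac{\sinh pr}{p\sinh r}\quad(p>0).\tag{13}$$

*Proof of Theorem 1(a).* Let $\mathbf m'$ be a Haar measure of level $l$, and write it in the form (11). For $c\in S$ and $k\in K_i$, write $ck=k'c^k$ with $k'\in K_i$ and $c^k\in S$. Since $s(y)k'=s(y\cdot k')$, right multiplication by $k$ replaces the coordinate $c$ by $c^k$. The measure $a^{2\dot\Lambda^i}\mathbf m'$ is right $K_i$-invariant, and $a^{2\dot\Lambda^i}\mathbf m$ is finite. So $a(c)^{2\dot\Lambda^i}\varrho(dc)$ is invariant under $c\mapsto c^k$.

Consider the convex function
$$M(\lambda)=\int a(c)^{2(\lambda-\dot\rho)}\,\varrho(dc)\in(0,\infty].$$
If $c$ has Levi component $\ell$, the Levi component of $c^k$ has first entry $|\ell k\mathbf e|$. Average over $k$, using (12) and the first formula in (13). This gives $M\circ s_i=M$ for every $i$.

Now $M(\dot\rho)=1$, and the convex hull of $\mathcal W\dot\rho$ is all of $\mathfrak a$. So $M\le1$ everywhere. This forces $a(c)=1$ almost surely.

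Consequently $\varrho$ is invariant under $c\mapsto c^k$, and $a(c^k)=1$ for almost every $(c,k)$. So $|\ell k\mathbf e|=1$ for all $k$, which means $\ell=1$. Thus $c\in N_i^+$ and $c^k=k^{-1}ck$. The support of $\varrho$ therefore lies in $N_{(2)}$ and is stable under conjugation by every $K_i$. By (F3) and induction it lies in every $N_{(n)}$. Hence $\varrho=\delta_1$ and $\mathbf m'=\mathbf m$. ∎

*Proof of Theorem 1(b).* The image of $\mathbf m_l$ under $g\mapsto g^*$ is a Haar measure, so it equals $\mathbf m_l$. Convergence of $g_\pm$ and covariance under analytic loops follow from Lemmas 3.1 and 4.2 and this symmetry.

Let $\Gamma$ be the set of $g$ such that $gk\in s(Y)$ for almost every $k\in K$. It has full measure. Suppose that $g,g'\in\Gamma$ have the same $g_-$, so that $g'=gb$ with $b\in G[[z]]$. Write $bk=k'c$ with $k'\in K$ and $c\in S$. The map $k\mapsto k'$ is a diffeomorphism of $K$. For almost every $k$, both $gk'$ and $gk'c$ therefore lie in $s(Y)$. This forces $c=1$, so $b\in K$. ∎

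*Proof of Theorem 1(c).* By (b), $\mathbf m_0$ is carried by the hyperfunction completion and is bi-invariant under analytic loops. Analytic diffeomorphisms act on that completion compatibly with both loop group actions [P4, §1]. The image of $\mathbf m_0$ under one of them is therefore a bi-invariant probability measure. By (F2) it is carried by $\mathbf L_0$, and by (a) it equals $\mathbf m_0$. ∎

## 8. The Harish-Chandra formula and orthogonality

The proof of (d) follows the pattern of the Bohr–Mollerup theorem: a functional equation and log-convexity determine the function.

*Proof of Theorem 1(d).* Let $\mathcal A=\{\lambda:p_{\alpha_i}(\lambda)>0\text{ for all }i\}$ be the open alcove. By (10),
$$\Psi(\lambda)=\int a^{2(\lambda-\dot\rho)}\,d\mathbf m_l$$
is finite on $\mathcal A$, and so is holomorphic on the tube over $\mathcal A$. Since $\Psi(\dot\rho)=1$, it suffices to show that $P=\Delta\Psi$ is constant on $\mathcal A$.

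*The functional equation.* The measure $a^{2\dot\Lambda^i}\mathbf m_l$ is $K_i$-bi-invariant. By (12) and the second formula in (13), $p_{\alpha_i}\Psi$ agrees on $\mathcal A$ with an $s_i$-invariant Laplace transform of a positive measure. Here we use
$$\frac{\sinh pr}{p}=\frac12\int_{-r}^re^{ps}\,ds.$$
That transform is finite on $\mathcal A\cup s_i\mathcal A$, so it is positive and analytic across the interior of their common face. The function $\Delta/p_{\alpha_i}$ is also $s_i$-invariant, positive and analytic there. Hence $P$ extends to a positive, real-analytic, $\mathcal W$-invariant function on the complement of the faces of codimension at least two.

*Log-convexity.* Take a reduced word for $w\in\mathcal W$, with coordinates $\eta_1,\dots,\eta_n,y$ as in Proposition 3.3. The variable $a$ is a function of $x$, since $s$ commutes with right multiplication by $T$. By (10),
$$\frac{d\mu_\Lambda}{d\mu_{l\omega_0}}=\frac{a^{2(\lambda-\dot\rho)}}{\Psi(\lambda)}.$$
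By Proposition 3.3, this density is a function of $y$ times $\prod_j(1+|\eta_j|^2)^{p_{\beta_j}(\dot\rho)-p_{\beta_j}(\lambda)}$. Therefore
$$2\log a+\sum_j\log(1+|\eta_j|^2)\,\dot\beta_j^\vee$$
is a function of $y$, and is independent of the $\eta_j$. Integrating over the $\eta_j$ shows that
$$\Psi(\lambda)\prod_jp_{\beta_j}(\lambda)\tag{14}$$
is, on $\mathcal A$, the Laplace transform of a positive measure. The walls of the $\beta_j$ are exactly those separating $\mathcal A$ from $w\mathcal A$.

*Conclusion.* Let $v$ be a regular element of the coroot lattice. For generic $\lambda_0\in\mathcal A$, the line $\lambda(t)=\lambda_0+t\kappa v$ avoids all faces of codimension at least two. Then $Q(t)=\log P(\lambda(t))$ is real-analytic and has period $1$. Let $\mathcal T$ be the discrete periodic set of times at which the line crosses a wall.

Take $w$ to be translation by $2N\kappa v$. Along the line, (14) continues to
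$$f(t)=\frac{P(\lambda(t))\prod_jp_{\beta_j}(\lambda(t))}{\Delta(\lambda(t))}.$$
This is real-analytic near $[0,2N]$, since the product cancels every zero of the denominator there.

By Landau's theorem, a finite endpoint of the interval of convergence of the Laplace transform of a positive measure is a singular point. So $f$ is such a transform on all of $[0,2N]$, and is log-convex there. The identity $-(\log|\sin\pi s|)''=\sum_{m\in\mathbb Z}(s-m)^{-2}$ gives
$$0\le(\log f)''(t)=Q''(t)+\sum_{t'\in\mathcal T\setminus[0,2N]}\frac1{(t-t')^2}.$$
At $t=N+s$, with $s\in[0,1]$, the sum is $O(1/N)$. Letting $N\to\infty$ gives $Q''\ge0$. A periodic convex function is constant.

Thus $\partial_vP(\lambda_0)=0$ for generic $\lambda_0$. The regular lattice vectors span $\mathfrak a$, so $P$ is constant. ∎

*Proof of Theorem 1(e).* For a unit highest weight vector $v_\Lambda$, equation (1) gives $|\phi^\Lambda_{v_\Lambda,v_\Lambda}|^2=a^{2\dot\Lambda}$. By (d), its integral is $1/\dim_q\Lambda$.

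The translates of $v_\Lambda$ under lifts of $\mathcal K$ span $L(\Lambda)$. So (2) shows that every $\phi^\Lambda_{v,w}$ is square-integrable. It also shows that the integral in (e) is invariant under simultaneous translation of $(v,v')$, and separately of $(w,w')$.

Each $K_i$ acts locally finitely, so we may differentiate. In each pair of variables the resulting sesquilinear pairing makes $e_i$ adjoint to $f_i$, and $h_i$ self-adjoint. Such a pairing between $L(\Lambda)$ and $L(\Lambda')$ is determined by its value on the highest weight vectors. It vanishes if $\Lambda\ne\Lambda'$, and is a multiple of the inner product otherwise. The value computed above fixes the constant. ∎
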